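\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kl}{Kl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
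\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title{Resonances of thin arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a convex cocompact subgroup of $\SL_2(\ZZ)$, or of the norm one group of a quaternion order, with critical exponent $\delta>\frac12$ has infinitely many resonances at least a fixed distance to the right of the Jakobson--Naud line $\Re s=\frac\delta2-\frac14$. For subgroups of $\SL_2(\ZZ)$, our lower bound for the essential spectral gap tends to $\frac13$ as $\delta\to1$, in place of $\frac14$.
\end{abstract}

\maketitle

\section{Introduction}
The decay of waves on a convex cocompact hyperbolic surface $\Gamma\backslash\HH$ of infinite area is governed by its resonances, the poles of the meromorphically continued resolvent $(\Delta-s(1-s))^{-1}$. The rightmost resonance is the critical exponent $\delta\in(0,1)$ of $\Gamma$. At high frequency the relevant quantity is the essential spectral gap
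\[
G(\Gamma):=\inf\{\sigma:\text{only finitely many resonances have }\Re s\ge\sigma\},
\]
which Jakobson and Naud~\cite{JN} conjectured to be $\frac\delta2$. Upper bounds have been studied extensively; see \cite{Naud,BD} and, for recent work, \cite{CD,Soares}. In the other direction, Jakobson and Naud proved that $G(\Gamma)\ge\frac\delta2-\delta^2$ when $\delta\le\frac12$, and that
\begin{equation}\label{e:JN}
G(\Gamma)\ge\frac\delta2-\frac14
\end{equation}
when $\delta>\frac12$ and $\Gamma$ lies in an arithmetic group. Later work, such as \cite{JNS}, produces resonances at low frequency on large covers, but to our knowledge \eqref{e:JN} has remained the best lower bound for a given surface in this class. Its proof works at frequencies high enough to separate all the lengths of closed geodesics involved. Can one pass the line $\frac\delta2-\frac14$ at which that argument stops?

We show here that one can, for every $\delta>\frac12$, when the ambient group is derived from a quaternion algebra. The resonances that we find occur in every large dyadic range of heights.

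To set up notation, let $K\subset\RR$ be a totally real field of degree $n$. Let $\mathcal A$ be a quaternion algebra over $K$ that is split at the identity embedding and ramified at the other real places. Let $\cO$ be an order of $\mathcal A$, and $\cO^1\subset\SL_2(\RR)$ its group of elements of norm one. The basic example is $\cO^1=\SL_2(\ZZ)$. By a convex cocompact subgroup we mean a finitely generated, non-elementary subgroup of infinite covolume in which every element other than the identity is hyperbolic. Write $N(\sigma,T)$ for the number of resonances $s$, counted with multiplicity, with $\Re s>\sigma$ and $T\le\Im s\le2T$.

\begin{theorem}\label{mainthm}
Let $\Gamma\subset\cO^1$ be convex cocompact with $\delta>\frac12$. Then
\[
G(\Gamma)>\frac\delta2-\frac14.
\]
More precisely, there is a constant $\eta_0=\eta_0(\Gamma)\in(0,\frac13)$ with the following property. If $0<\eta<\eta_0$, $0<\sigma<(1+\eta)(\frac\delta2-\frac14)$ and $\eps>0$, then for all sufficiently large $T$,
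\begin{equation}\label{e:count}
N(\sigma,T)\ge\max\Bigl\{1,\ T^{2-\delta-\frac{4(1-\delta)}{1-\eta}-\eps}\Bigr\}.
\end{equation}
If $\Gamma\subset\SL_2(\ZZ)$ and $\delta>\frac45$, one may take $\eta_0=\frac{5\delta-4}{3(2-\delta)}$, so that
\begin{equation}\label{e:explicit}
G(\Gamma)\ge\frac{(2\delta-1)(\delta+1)}{6(2-\delta)}.
\end{equation}
\end{theorem}

The right-hand side of \eqref{e:JN} is always less than $\frac14$. That of \eqref{e:explicit} exceeds $\frac14$ for $\delta\ge0.93$ and tends to $\frac13$ as $\delta\to1$, while the exponent in \eqref{e:count} tends to $1-\eps$. There are convex cocompact subgroups of $\SL_2(\ZZ)$ with $\delta$ arbitrarily close to $1$; see \cite[Sec.~1]{JN}.

We outline the proof for $\Gamma\subset\SL_2(\ZZ)$. There are about $X^{2\delta}$ closed geodesics whose trace has size $X$. Resonances at height $T$ control how these are distributed among intervals of traces of length $Q=X/T$. The bound \eqref{e:JN} comes from $Q\asymp1$, where the integrality of the traces forces a large fluctuation. We take $Q=X^\eta$. Integrality is invisible at this scale, but the trace is not uniformly distributed modulo $q$. Indeed, the mean of $e(\tr g/q)$ over $\SL_2(\ZZ/q\ZZ)$ is essentially a Kloosterman sum divided by $q^2$. A uniform spectral gap transfers this bias to the closed geodesics of $\Gamma$. Each of roughly $Q$ frequencies $1/q$, $q\asymp Q$, then carries a fluctuation of relative size about $Q^{-3/2}$. We add these up with Bessel's inequality, and the total improves on the case $Q\asymp 1$ exactly when $\delta>\frac12$.

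Several of the ingredients have a history for the modular surface. Bogomolny, Leyvraz and Schmit~\cite{BLS} expanded the multiplicities of its length spectrum in rational frequencies in order to explain its Poisson statistics, and Peter~\cite{Peter} justified the expansion. Sarnak~\cite{Sarnak} and Li and Sarnak~\cite{LiSarnak} reached the corresponding range of the number variance through the Kuznetsov formula, where the size of Kloosterman sums plays the same role as it does here. Our surfaces have neither a class number formula nor a cusp, so we rely on expansion instead, as in Bourgain, Gamburd and Sarnak~\cite{BGS}. The use of moduli with two prime factors to keep Kloosterman sums large is due to Michel~\cite{Michel}.

Theorem~\ref{mainthm} falls short of the conjectured value $\frac\delta2$. The bias modulo $q$ cannot be expected to reach that value, since even $\eta=1$ would give only $\delta-\frac12$. Note also that \eqref{e:JN} holds for subgroups of any group commensurable with $\cO^1$. In that generality our theorem applies only after passing to a subgroup of finite index.

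\section{Selberg Zeta Functions}\label{sec:zeta}

In this section $\Gamma$ is any convex cocompact group with $\delta>\frac12$, and $M=\Gamma\backslash\HH$. We write $e(x)=e^{2\pi ix}$. Implied constants may depend on $\Gamma$ and on fixed parameters such as $\eps,\sigma,\eta$, but never on a representation or a modulus. All representations are unitary and finite-dimensional.

For $\gamma\ne1$, define the length $\ell_\gamma>0$ by $\lvert\tr\gamma\rvert=2\cosh(\ell_\gamma/2)$. If $\gamma$ is a positive power of the primitive element $\gamma_0$, put $\Lambda(\gamma)=\ell_{\gamma_0}/(1-e^{-\ell_\gamma})$. For a representation $\rho$ of $\Gamma$ and $\Re s>\delta$, let
\[
L(s,\rho)=\prod_{[\gamma_0]}\prod_{k\ge0}\det\bigl(1-\rho(\gamma_0)e^{-(s+k)\ell_{\gamma_0}}\bigr),
\qquad\text{so that}\qquad
\frac{L'}{L}(s,\rho)=\sum_{[\gamma]}\Lambda(\gamma)\tr\rho(\gamma)\,e^{-s\ell_\gamma}.
\]
Here $[\gamma_0]$ runs over the primitive conjugacy classes and $[\gamma]$ over all nontrivial ones. The Selberg zeta function is $Z(s)=L(s,1)$. We need the following known facts.

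\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{(Patterson, Lax--Phillips; see \cite{Borthwick})} The bottom of the spectrum of $\Delta$ on $L^2(M)$ is a simple isolated eigenvalue $\lambda_0=\delta(1-\delta)$ with a positive eigenfunction, and $Z(\delta)=0$.
\item \textup{(\cite{PP})} The non-real zeros of the entire function $Z$ are the non-real resonances, with the same multiplicities.
\item \textup{(\cite{GLZ})} In any fixed vertical strip, $\log|Z(s)|\le C(1+\lvert\Im s\rvert)^\delta$.
\end{enumerate}
\end{theorem}

We also use Landau's lemma \cite[Sec.~3.9]{Titchmarsh} together with Jensen's formula. If $f$ is holomorphic and $|f(s)/f(s_0)|\le e^{B}$ on $|s-s_0|\le8$, where $B\ge1$, then $f$ has $O(B)$ zeros $z$ with $|z-s_0|\le4$, and
\begin{equation}\label{e:landau}
\frac{f'}{f}(s)=\sum_{|z-s_0|\le4}\frac1{s-z}+O(B)\qquad(|s-s_0|\le2).
\end{equation}

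The next lemma is standard. The growth bound is essentially \cite[Thm.~1.1]{JNS}, which is stated for representations with finite image, and the full divisor of $L(s,\rho)$ is described in \cite{DP}. We include a proof of the part that we need.

\begin{lemma}\label{lem:twisted}
Let $\rho$ be a representation of $\Gamma$ on a space $V$ of dimension $d$. Then $L(s,\rho)$ is entire and $\log|L(s,\rho)|\le Cd(1+|s|^2)$. If $L(s,\rho)=0$ and $\Re s>\frac12$, then $s$ is real, and there is a nonzero function $\Phi\colon\HH\to V^*$, square-integrable on $M$, with
\[
\Delta\Phi=s(1-s)\Phi,\qquad\Phi(\gamma z)=\rho^*(\gamma)\Phi(z)\quad(\gamma\in\Gamma).
\]
\end{lemma}

\begin{proof}
After conjugation, $\Gamma$ is a classical Schottky group~\cite{Button}. Thus there are finitely many open discs $D_a$ with real centres and disjoint closures, a pairing $a\leftrightarrow\bar a$, and generators $\gamma_a=\gamma_{\bar a}^{-1}$ mapping the complement of $D_{\bar a}$ onto the closure of $D_a$. On the Bergman space of $V$-valued functions on $D=\bigcup D_a$, define
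\[
\cL_sF(x)=\sum_{a\ne\bar b}\gamma_a'(x)^s\rho(\gamma_a)^{-1}F(\gamma_ax)\qquad(x\in D_b).
\]
Here and below, powers are taken with the logarithm that is real for real $x$. Then $L(s,\rho)=\det(1-\cL_s)$, and this is entire; see \cite[Sec.~2]{JNS} and \cite[Sec.~2]{MN}.

The operator $\cL_s$ is the restriction to fixed smaller concentric discs, followed by an operator of norm $O(e^{C|s|})$. Its $j$th singular value is therefore $O(e^{C|s|-cj/d})$. By Weyl's inequality,
\[
\log|L(s,\rho)|\le\sum_{j\ge1}\log\bigl(1+Ce^{C|s|-cj/d}\bigr)\ll d(1+|s|^2).
\]

Now suppose that $L(s,\rho)=0$ and $\Re s>\frac12$. There is a nonzero continuous functional $\mu$ with $\mu\circ\cL_s=\mu$. It extends to all $F$ that are holomorphic near the limit set, by $\mu(F)=\mu(\cL_s^mF)$ for large $m$. For such $F$, put $(F|\gamma)(x)=\gamma'(x)^s\rho(\gamma)^{-1}F(\gamma x)$. If $F$ vanishes outside $D_a$, then $\cL_sF=F|\gamma_a$. If $F$ vanishes in $D_a$, then $F|\gamma_a$ vanishes outside $D_{\bar a}$, so $\cL_s(F|\gamma_a)=F$. Hence $\mu(F|\gamma)=\mu(F)$ for all $F$ and all $\gamma\in\Gamma$.

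Let $P_z(x)=\Im z/((x-z)(x-\bar z))$ be the Poisson kernel, and define $\Phi(z)(v)=\mu(P_z^s\,v)$ for $v\in V$. The two identities in the statement follow from $\Delta_zP_z^s=s(1-s)P_z^s$ and $P_{\gamma z}(\gamma x)\gamma'(x)=P_z(x)$. The value $\mu(F)=\mu(\cL_sF)$ is bounded in terms of the supremum of $|F|$ on a fixed compact subset of $D$. So on the fundamental domain $\HH\setminus D$, the function $|\Phi(z)|$ is at most a constant times $(\Im z/(1+|z|^2))^{\Re s}$. This is square-integrable because $\Re s>\frac12$.

For large $|z|$ we have
\[
P_z(x)^s=\Bigl(\frac{\Im z}{|z|^2}\Bigr)^s\sum_{j,k\ge0}\frac{(s)_j(s)_k}{j!\,k!}\,\frac{x^{j+k}}{z^j\bar z^k},
\]
where the rising factorials $(s)_j$ are nonzero. If $\Phi$ were zero, then $\mu$ would annihilate all $V$-valued polynomials. These are dense by Runge's theorem, so $\Phi\ne0$. Finally, $\Delta$ is essentially self-adjoint on the complete surface $M$. Thus $s(1-s)$ is real, and so is $s$.
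\end{proof}

Let $\cZ(\rho)$ be the multiset of zeros of $L(s,\rho)$ in $\Re s>\frac12$. It lies in $(\frac12,\delta]$. Fix a finite symmetric generating set $\cS$ of $\Gamma$, and put
\[
\kappa(\rho)=\min_{|v|=1}\sum_{\gamma\in\cS}|\rho(\gamma)v-v|^2.
\]
The following is a version of the Brooks--Burger transfer principle; compare \cite[Thm.~1.2]{BGS}.

\begin{lemma}\label{lem:transfer}
There is a constant $c=c(\Gamma)>0$ such that every $s\in\cZ(\rho)$ satisfies $s\le\delta-c\kappa(\rho)$.
\end{lemma}

\begin{proof}
Let $\varphi_0>0$ be the normalized eigenfunction for $\lambda_0$. Let $F$ be a smooth $\rho$-equivariant function with compact support modulo $\Gamma$, and put $f=F/\varphi_0$. Integration by parts gives
\[
\mathcal E:=\int_M\bigl(|\nabla F|^2-\lambda_0|F|^2\bigr)=\int_M\varphi_0^2|\nabla f|^2.
\]
The scalar function $|F|$ on $M$ satisfies $|\nabla|F||\le|\nabla F|$. Put $m=\int_M|F|\varphi_0$. As $\lambda_0$ is simple and isolated,
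\begin{equation}\label{e:ground}
\|F\|^2-m^2=\int_M\varphi_0^2\,(|f|-m)^2\ll\mathcal E.
\end{equation}

Fix a ball $B_0\subset\HH$ and a ball $B$ containing $B_0$ and $\gamma B_0$ for all $\gamma\in\cS$. On $B$ we have $\varphi_0\gg1$, and the map $B\to M$ has bounded multiplicity. Let $v$ be the mean of $f$ on $B$. Poincar\'e's inequality, applied to each coordinate, gives $\int_B|f-v|^2\ll\mathcal E$. Since
\[
\rho(\gamma)v-v=\rho(\gamma)(v-f(z))+(f(\gamma z)-v),
\]
integration over $z\in B_0$ gives $\kappa(\rho)|v|^2\ll\mathcal E$. Next, square the inequality $m\le\bigl||f|-m\bigr|+|f-v|+|v|$ and integrate it over $B$. By \eqref{e:ground} we get $m^2\ll\mathcal E+|v|^2$. As $\kappa(\rho)\le4|\cS|$, it follows that $\kappa(\rho)\|F\|^2\ll\mathcal E$.

The spectrum of $\Delta$ on $\rho$-equivariant functions therefore lies in $[\lambda_0+c\kappa(\rho),\infty)$. The same holds for $\rho^*$, since $\kappa(\rho^*)=\kappa(\rho)$. For $s\in\cZ(\rho)$, Lemma~\ref{lem:twisted} now gives
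\[
c\kappa(\rho)\le s(1-s)-\delta(1-\delta)=(\delta-s)(\delta+s-1)\le\delta-s.\qedhere
\]
\end{proof}

\subsection{An explicit formula}
We use test functions that oscillate linearly in the trace. Fix a smooth function $w\ge0$, supported in $[1,1.01]$ and not identically zero. For large $X$, real $\alpha$ and $\ell>0$, write $u=2\cosh(\ell/2)$ and define
\[
h_\alpha(\ell)=w(u/X)\,e(-\alpha u),\qquad H_\alpha(s)=\int_0^\infty h_\alpha(\ell)e^{s\ell}\,d\ell.
\]
On the support of $h_\alpha$ we have $e^\ell\asymp X^2$. In particular, $H_0(s)$ is positive and $H_0(s)\asymp X^{2s}$ for $s\in[\frac12,1]$. The sums to be studied are
\[
\Psi(X,\rho)=\sum_{[\gamma]}\Lambda(\gamma)h_0(\ell_\gamma)\tr\rho(\gamma),
\qquad
\Sigma(\alpha)=\sum_{[\gamma]}\Lambda(\gamma)h_\alpha(\ell_\gamma).
\]

\begin{lemma}\label{lem:explicit}
If $\rho$ has dimension $d$, then $\#\cZ(\rho)\ll d$ and
\[
\Psi(X,\rho)=\sum_{z\in\cZ(\rho)}H_0(z)+O(dX^{1+\eps}).
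\]
In particular, $\Psi(X,1)\asymp X^{2\delta}$.
\end{lemma}

\begin{proof}
The Euler product gives $\log L(2+it,\rho)\ll d$. By Lemma~\ref{lem:twisted}, we may apply \eqref{e:landau} at $s_0=2+it$ with $B\ll d(1+t^2)$. The case $t=0$ gives the bound for $\#\cZ(\rho)$. For general $t$ we get
\[
\frac{L'}{L}(s,\rho)-\sum_{z\in\cZ(\rho)}\frac1{s-z}\ll d(1+t^2)
\qquad\bigl(\tfrac{1+\eps}2\le\Re s\le2,\ \Im s=t\bigr),
\]
and the left-hand side is holomorphic in this strip. Also $H_0(s)\ll X^{2\Re s}(1+|t|)^{-4}$, by integration by parts. Fourier inversion gives
\[
\Psi(X,\rho)=\frac1{2\pi i}\int_{\Re s=2}H_0(s)\frac{L'}{L}(s,\rho)\,ds.
\]
Each term $1/(s-z)$ contributes exactly $H_0(z)$, because $h_0$ is supported in $\ell>0$. For the remainder, we move the contour to $\Re s=\frac{1+\eps}{2}$. The last assertion follows from $\delta\in\cZ(1)$ and the positivity of $H_0$.
\end{proof}

\subsection{Bounding the spectral side}
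We next show that the sums $\Sigma(1/q)$ are small in mean square unless there are resonances at height about $\pi X/q$. As in \cite{JN}, the input is the bound of Guillop\'e, Lin and Zworski.

\begin{proposition}\label{prop:spectral}
Fix $\sigma\in(0,\frac12)$. Let $T$ be large, let $1\le Q\le T^{1/2}$, and put $X=\frac{3}{2\pi}TQ$. Let $\cQ\subset[Q,1.01Q]$ be a set of real numbers whose mutual distances are $\gg1$. Then
\[
\sum_{q\in\cQ}|\Sigma(1/q)|^2\ll X^\eps\bigl(X^{4\sigma}T^{1+2\delta}+X^2T^\delta N(\sigma,T)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\alpha=1/q$ with $q\in\cQ$, and let $t=\Im s$. The phase in the integral $H_\alpha(s)$ is $t\ell-2\pi\alpha u$. Its first derivative in $\ell$ is $t-\pi\alpha\sqrt{u^2-4}$, and its higher derivatives are $O(T)$. On the support of $h_\alpha$ we have $1.48T<\pi\alpha\sqrt{u^2-4}<1.52T$. Put $I=(1.4T,1.6T)$. Since $X\le T^2$, repeated integration by parts gives
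\begin{equation}\label{e:nonstat}
H_\alpha(s)\ll(T+|t|)^{-10}\qquad(0\le\Re s\le2,\ t\notin I).
\end{equation}

Let $\cR$ be the multiset of zeros of $Z$ with $\Re z>\sigma$ and $T\le\Im z\le2T$. Then $\#\cR=N(\sigma,T)$ by Theorem~\ref{thm:known}(2), and $\Re z\le\frac12$ on $\cR$ by Lemma~\ref{lem:twisted}. We split $Z'/Z=A_1+A_2$, where
\[
A_2(s)=\sum_{z\in\cR}\frac{e^{(s-z)^2}}{s-z}.
\]
Put $\sigma_1=\sigma+\eps/4$ and $\sigma_2=\frac12+\eps/4$, with $\eps$ small. By Theorem~\ref{thm:known}(3), formula \eqref{e:landau} applies to $Z$ at $s_0=2+it$, $t\asymp T$, with $B\ll T^\delta$. In particular, $\cR$ has $O(T^\delta)$ points in each unit interval of heights. Thus for $\sigma_2\le\Re s\le2$,
\begin{equation}\label{e:A2}
A_2(s)\ll\sum_{z\in\cR}e^{-(t-\Im z)^2}\ll T^\delta,
\qquad\text{and so}\qquad
\int_I|A_2(\sigma_2+it)|^2\,dt\ll T^\delta\,\#\cR.
\end{equation}

The function $A_1$ is holomorphic for $\sigma_1\le\Re s\le2$, $t\in\overline I$, and in this rectangle
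\begin{equation}\label{e:A1}
A_1(s)\ll T^\delta.
\end{equation}
Indeed, a zero in \eqref{e:landau} that is not in $\cR$ has real part at most $\sigma$, and contributes $O(1)$. A zero in \eqref{e:landau} that is in $\cR$ contributes $(1-e^{(s-z)^2})/(s-z)\ll1$. The other points of $\cR$ have $|t-\Im z|\ge3$, and contribute $O(T^\delta)$ in total.

We have $\Sigma(\alpha)=\frac1{2\pi i}\int_{\Re s=2}H_\alpha(s)\frac{Z'}{Z}(s)\,ds$. We discard the range $t\notin I$, and move the integral involving $A_j$ to $\Re s=\sigma_j$. By \eqref{e:nonstat}--\eqref{e:A1}, this gives
\[
\Sigma(\alpha)=\int_0^\infty h_\alpha(\ell)g(\ell)\,d\ell+O(T^{-1}),
\qquad
g(\ell)=\sum_{j=1}^2\frac{e^{\sigma_j\ell}}{2\pi}\int_IA_j(\sigma_j+it)e^{it\ell}\,dt.
\]
The function $g$ does not depend on $q$. Substitute $v=u/X$, and note that $d\ell/dv\asymp1$. Then
\[
\Sigma(1/q)=\widehat f(X/q)+O(T^{-1}),\qquad f(v)=w(v)g(\ell)\frac{d\ell}{dv},\qquad\widehat f(y)=\int f(v)e(-yv)\,dv.
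\]
Plancherel's theorem in $\ell$, with \eqref{e:A2} and \eqref{e:A1}, gives
\[
\|f\|_2^2\ll X^{4\sigma_1}T^{1+2\delta}+X^{4\sigma_2}T^\delta\,\#\cR.
\]
The points $X/q$ have mutual distances $\gg X/Q^2\gg T^{1/2}$, and $f$ is supported in $[1,1.01]$. By the Sobolev inequality on unit intervals and Plancherel's theorem in $v$,
\[
\sum_{q\in\cQ}|\widehat f(X/q)|^2\ll\|\widehat f\|_2^2+\|\widehat f\,'\|_2^2\ll\|f\|_2^2.
\]
The error terms contribute $O(QT^{-2})$, which is negligible.
\end{proof}

\section{Congruence Averaging}\label{sec:averaging}

From now on $\Gamma\subset\cO^1$. In this section we evaluate the real part of $\Sigma(1/q)$ by replacing an additive character of the trace with its mean over a finite group. For subgroups of $\SL_2(\ZZ)$, one has $K=\QQ$, $\varpi_p=p$ and $\phi_q=1$ in what follows.

Let $P$ be large. Let $\cP$ be the set of primes $p\in[P,2P]$ that split completely in the Hilbert class field of $K$. By Chebotarev's theorem, $\#\cP\asymp P/\log P$. For each $p\in\cP$ choose a prime ideal of $K$ above $p$. It is principal and has norm $p$. By Dirichlet's unit theorem, it has a generator $\varpi_p>0$ with
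\begin{equation}\label{e:conj}
10n\le|\iota(\varpi_p)|\ll1\qquad\text{for every embedding }\iota\ne\mathrm{id}\text{ of }K.
\end{equation}
It follows that $\varpi_p\asymp P$. A \emph{modulus} is a product $q=\varpi_p\varpi_{p'}$ with $p,p'\in\cP$ distinct. It is a real number of size $P^2$. Since $P$ is large, $\cO/\varpi_p\cO\cong M_2(\FF_p)$, and reduction gives a homomorphism
\[
\Gamma\to G_q:=\SL_2(\FF_p)\times\SL_2(\FF_{p'}).
\]

For $\gamma\in\Gamma$ we have the factorization
\begin{equation}\label{e:factor}
e\Bigl(\frac{\tr\gamma}q\Bigr)=\psi_q(\gamma)\phi_q(\gamma),
\qquad
\psi_q(\gamma)=e\Bigl(\Tr_{K/\QQ}\frac{\tr\gamma}q\Bigr),
\qquad
\phi_q(\gamma)=e\Bigl(-\sum_{\iota\ne\mathrm{id}}\frac{\iota(\tr\gamma)}{\iota(q)}\Bigr).
\end{equation}
To describe $\psi_q$, identify $\cO_K/\varpi_p\cO_K$ with $\FF_p$, and define $c_p\in\FF_p$ by $e(\Tr_{K/\QQ}(x/\varpi_p))=e(c_px/p)$. We have $c_p\ne0$ because $p$ is unramified. By the Chinese remainder theorem, $\psi_q$ comes from the following class function on $G_q$:
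\begin{equation}\label{e:aa}
\psi_q(g,g')=e\Bigl(\frac{a\tr g}p\Bigr)e\Bigl(\frac{a'\tr g'}{p'}\Bigr),
\qquad a=c_p\varpi_{p'}^{-1}\in\FF_p^\times,\quad a'=c_{p'}\varpi_p^{-1}\in\FF_{p'}^\times.
\end{equation}
Define the real numbers
\[
\Kl(a;p)=\sum_{x\in\FF_p^\times}e\Bigl(\frac{a(x+x^{-1})}p\Bigr),
\qquad
k_q=\frac{\Kl(a;p)\Kl(a';p')}{(p^2-1)(p'^2-1)}.
\]

\begin{lemma}\label{lem:local}
Write $\psi_q=\sum_\xi c(\xi)\tr\xi$, where $\xi$ runs over the irreducible representations of $G_q$. Then $c(1)=k_q$, and $c(\xi)\ll P^{-3}\dim\xi$ for every $\xi$.
\end{lemma}

\begin{proof}
By \eqref{e:aa}, it is enough to consider the function $e(a\tr g/p)$ on $\SL_2(\FF_p)$. We must show that its mean is $\Kl(a;p)/(p^2-1)$, and that its inner product with an irreducible character $\tr\xi$ is $O(p^{-3/2}\dim\xi)$.

The number of matrices of trace $t$ is $p^2+p\bigl(\frac{t^2-4}p\bigr)$, and the number of $x\in\FF_p^\times$ with $x+x^{-1}=t$ is $1+\bigl(\frac{t^2-4}p\bigr)$. Hence $\sum_ge(a\tr g/p)=p\Kl(a;p)$. This gives the mean, which is $O(p^{-3/2})$ by Weil's bound.

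If $\xi$ is nontrivial then $\dim\xi\ge(p-1)/2$, so we need the bound $O(p^{-1/2})$. We use the character table of $\SL_2(\FF_p)$. The two central elements contribute $O(p^{-2})$. There are $O(p^2)$ non-semisimple elements, on which $\tr\xi\ll\sqrt p$, and they contribute $O(p^{-1/2})$. Each of the two tori $\mathbb T$, of order $p\pm1$, contributes
\[
\frac1{2|\mathbb T|}\sum_{x\in\mathbb T\setminus\{\pm1\}}e\Bigl(\frac{a\tr x}p\Bigr)\overline{\tr\xi(x)}.
\]
On $\mathbb T\setminus\{\pm1\}$, the function $\tr\xi$ is, up to sign, a sum of at most two characters of $\mathbb T$. The torus is a conic with two geometric points removed, and $\tr x$ has a simple pole at each of them. By Weil's bound for character sums on curves, the sum over $x$ is $O(\sqrt p)$.
\end{proof}

We turn to $\phi_q$. For $\iota\ne\mathrm{id}$, the algebra $\mathcal A$ is ramified at $\iota$. This gives a representation $\tau_\iota\colon\Gamma\to\SU(2)$ with $\tr\tau_\iota(\gamma)=\iota(\tr\gamma)$. By \eqref{e:conj} we have $\sum_{\iota\ne\mathrm{id}}|\iota(q)|^{-1}\le\frac1{100}$, and so
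\begin{equation}\label{e:phipos}
\Re\phi_q(\gamma)\ge\tfrac12.
\end{equation}
Expand the exponential defining $\phi_q$ in its Taylor series. The term of degree $k$ is a combination of the traces of $k$-fold tensor products of the $\tau_\iota$, and the absolute values of its coefficients sum to at most $1/k!$. Keeping the terms with $2^k\le P^{1/2}$, we obtain
\begin{equation}\label{e:taylor}
\phi_q(\gamma)=\sum_\tau b(\tau)\tr\tau(\gamma)+O(P^{-10}),
\qquad\dim\tau\le P^{1/2},\qquad\sum_\tau|b(\tau)|\dim\tau\ll1.
\end{equation}
We therefore need a zero-free region for the representations $\xi\otimes\tau$.

\begin{lemma}\label{lem:theta}
There is a constant $\theta\in(\frac12,\delta)$ such that the following holds for all large $P$. If $q$ is a modulus, $\xi$ is a nontrivial irreducible representation of $G_q$, and $\tau$ is a representation of $\Gamma$ with $\dim\tau\le P^{1/2}$, then $\cZ(\xi\otimes\tau)\subset(\frac12,\theta]$.

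If $\Gamma\subset\SL_2(\ZZ)$, $\delta>\frac45$ and $\tau=1$, then any fixed $\theta\in(\frac\delta6+\frac23,\delta)$ has this property.
\end{lemma}

\begin{proof}
We first check that $\Gamma$ is Zariski dense in $\operatorname{Res}_{K/\QQ}\SL_1(\mathcal A)$, which over $\CC$ is $\SL_2^n$. Let $K_0\subset K$ be generated by the numbers $(\tr\gamma)^2$. For $\gamma\ne1$ and $\iota\ne\mathrm{id}$ we have $|\iota(\tr\gamma)|\le2<\lvert\tr\gamma\rvert$. So only one embedding of $K$ is trivial on $K_0$, and $K_0=K$. As $\Gamma$ is non-elementary, its Zariski closure surjects onto each factor $\SL_2$. Suppose that the closure is a proper subgroup. By Goursat's lemma, its image in some pair of factors $\PGL_2\times\PGL_2$ is then the graph of an automorphism, which is necessarily inner. Two distinct embeddings would then agree on $K_0$, a contradiction.

Embed $\Gamma$ in $\GL_{4n}(\ZZ)$ through its action on $\cO$. Its Zariski closure is connected, simply connected and semisimple. By strong approximation \cite{Nori,Weisfeiler}, the map $\Gamma\to G_q$ is onto for large $P$. By Salehi Golsefidy and Varj\'u \cite[Thm.~1]{SGV}, the Cayley graphs of the reductions of $\Gamma$ modulo squarefree integers without small prime factors form a family of expanders. The group $G_q$ is a quotient of the reduction modulo $pp'$. Hence there is $\kappa_0>0$ such that $\kappa(\rho)\ge\kappa_0$ for every representation $\rho$ of $G_q$ with no nonzero invariant vector.

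Regard a unit vector of $\xi\otimes\tau$ as a $\dim\xi\times\dim\tau$ matrix $U$ with Hilbert--Schmidt norm $\|U\|_2=1$. The element $\gamma$ sends it to $U_\gamma=\xi(\gamma)U\tau(\gamma)^t$. The matrix $W=(UU^*)^{1/2}$ has $\|W\|_2=1$ and rank at most $\dim\tau$. Since $\dim\xi\ge(P-1)/2$, the projection of $W$ onto the scalar matrices has squared norm
\[
\frac{(\tr W)^2}{\dim\xi}\le\frac{\dim\tau}{\dim\xi}\le\frac12.
\]
By Schur's lemma, only the scalars are invariant under conjugation by $\xi$. Recall the Powers--St{\o}rmer inequality \cite{PS}, which says that $\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1$ for $A,B\ge0$. It gives
\[
\frac{\kappa_0}2\le\sum_{\gamma\in\cS}\|\xi(\gamma)W\xi(\gamma)^*-W\|_2^2
\le\sum_{\gamma\in\cS}\|U_\gamma U_\gamma^*-UU^*\|_1
\le2\sum_{\gamma\in\cS}\|U_\gamma-U\|_2.
\]
Thus $\kappa(\xi\otimes\tau)\ge\kappa_0^2/(16|\cS|)$, and the first assertion follows from Lemma~\ref{lem:transfer}.

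For the second, let $\Gamma(q)$ be the kernel of reduction modulo $q$. Calder\'on and Magee \cite[Thm.~2]{CM} prove the following for $\delta>\frac45$ and $\theta\in(\frac\delta6+\frac23,\delta)$: if all prime factors of $q$ are sufficiently large, then $\Gamma(q)\backslash\HH$ and $\Gamma\backslash\HH$ have the same number of eigenvalues in $[0,\theta(1-\theta)]$, counted with multiplicity. Every eigenfunction on the cover with an eigenvalue in this interval is therefore $\Gamma$-invariant. A zero $s>\theta$ of $L(s,\xi)$ would contradict this, by Lemma~\ref{lem:twisted}.
\end{proof}

For the explicit bound we also use a density estimate of the kind introduced by Sarnak and Xue~\cite{SX} and adapted to infinite area by Gamburd~\cite{Gamburd}.

\begin{lemma}\label{lem:density}
If $\Gamma\subset\SL_2(\ZZ)$ and $q$ is a modulus, then
\[
\sum_\xi\dim\xi\sum_{z\in\cZ(\xi)}q^{6z}\ll q^{6+\eps}.
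\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:explicit} to the regular representation of $G_q$, with $q^3$ in place of $X$. The sum over zeros is $\asymp$ the sum in the statement, and the error term is $O(q^{6+\eps})$. The character of the regular representation is $|G_q|\le q^3$ at the identity and zero elsewhere, and $\Lambda(\gamma)\ll\log q$ for the classes that occur. So it is enough to show that there are $O(q^{3+\eps})$ classes $[\gamma]$ with $\gamma\equiv1\pmod q$ and $\lvert\tr\gamma\rvert\ll q^3$.

All closed geodesics lie in a compact part of $M$. Each of these classes therefore has a representative $\gamma=\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)$ with entries $O(q^3)$. The conditions $\gamma\equiv1\pmod q$ and $\det\gamma=1$ force $\tr\gamma\equiv2\pmod{q^2}$. This leaves $O(q)$ choices for the trace and $O(q^2)$ choices for $a$. These determine $bc=ad-1$, which is nonzero because $\gamma$ is hyperbolic. There are then $O(q^\eps)$ choices for $(b,c)$.
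\end{proof}

We can now specify the constant in Theorem~\ref{mainthm}. With $\theta$ as in the first part of Lemma~\ref{lem:theta}, put
\begin{equation}\label{e:eta0}
\eta_0=\begin{dcases}
\frac{5\delta-4}{3(2-\delta)}&\text{if }\Gamma\subset\SL_2(\ZZ)\text{ and }\delta>\tfrac45,\\
\tfrac23(\delta-\theta)&\text{otherwise.}
\end{dcases}
\end{equation}
In both cases $0<\eta_0<\frac13$.

\begin{proposition}\label{prop:average}
Fix $\eta\in(0,\eta_0)$ and suppose that $P^2\asymp X^\eta$. There is a constant $c>0$ such that, for every modulus $q$,
\[
\Re\Sigma(1/q)=k_qM_q+O(P^{-3}X^{2\delta-c}),
\]
where $M_q$ is a positive number with $M_q\asymp X^{2\delta}$.
\end{proposition}

\begin{proof}
The cosine is even, so the sign of $\tr\gamma$ plays no role, and \eqref{e:factor} gives
\[
\Re\Sigma(1/q)=\Re\sum_{[\gamma]}\Lambda(\gamma)h_0(\ell_\gamma)\psi_q(\gamma)\phi_q(\gamma).
\]
Insert the expansion of Lemma~\ref{lem:local}. The trivial representation contributes $k_qM_q$, where
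\[
M_q=\sum_{[\gamma]}\Lambda(\gamma)h_0(\ell_\gamma)\Re\phi_q(\gamma)\asymp X^{2\delta}
\]
by \eqref{e:phipos} and Lemma~\ref{lem:explicit}. In the other terms we use \eqref{e:taylor}. Since $\sum_\xi(\dim\xi)^2=|G_q|\asymp P^6$, their total is
\[
\ll P^{-3}\bigl(E+P^{-4}X^{2\delta}\bigr),
\qquad
E=\sum_\tau|b(\tau)|\sum_{\xi\ne1}\dim\xi\,|\Psi(X,\xi\otimes\tau)|.
\]
It remains to show that $E\ll X^{2\delta-c}$.

In the second case of \eqref{e:eta0}, Lemmas~\ref{lem:explicit} and~\ref{lem:theta} give $\Psi(X,\xi\otimes\tau)\ll\dim\xi\dim\tau\,X^{2\theta+\eps}$. Hence $E\ll X^{3\eta+2\theta+\eps}$, which suffices because $3\eta<2(\delta-\theta)$.

In the first case only $\tau=1$ occurs. As $\theta$ decreases to $\frac\delta6+\frac23$, the quantity $\frac{\delta-\theta}{3(1-\theta)}$ tends to $\eta_0$. We may therefore choose $\theta$ in the second part of Lemma~\ref{lem:theta} so that $3\eta(1-\theta)<\delta-\theta$. Since $\eta<\frac13$, we have $X\ge q^3$, and so $X^{2z}\le(X/q^3)^{2\theta}q^{6z}$ for $z\le\theta$. Lemmas~\ref{lem:explicit} and~\ref{lem:density} now give
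\[
E\ll(X/q^3)^{2\theta}q^{6+\eps}+q^3X^{1+\eps}\ll X^{2\theta+6\eta(1-\theta)+\eps}.
\]
In the last step we used $q^3X=(X/q^3)q^6$ and $2\theta>1$. The final exponent is less than $2\delta$ when $\eps$ is small.
\end{proof}

\section{Kloosterman Sums}\label{sec:kloosterman}

Proposition~\ref{prop:average} is useful only when $|k_q|$ is not much smaller than $P^{-3}$. In this section we show that this holds for most moduli, and then finish the proof. We use the quantitative form of Katz's vertical Sato--Tate law.

\begin{theorem}[\cite{Katz,Niederreiter}]\label{thm:katz}
For every interval $J\subset[-1,1]$, the number of $b\in\FF_p^\times$ such that
\[
\frac1{2\sqrt p}\sum_{x\in\FF_p^\times}e\Bigl(\frac{x+bx^{-1}}p\Bigr)\in J
\]
is $\frac{2p}\pi\int_J\sqrt{1-y^2}\,dy+O(p^{3/4})$, with an absolute implied constant.
\end{theorem}

\begin{lemma}\label{lem:moduli}
For all large $P$ there are a number $Q\asymp P^2$ and a set of moduli $\cQ\subset[Q,1.01Q]$, with mutual distances $\gg1$, such that
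\[
\#\cQ\gg\frac{P^2}{(\log P)^2}
\qquad\text{and}\qquad
|k_q|\gg\frac1{P^3(\log P)^4}\quad(q\in\cQ).
\]
\end{lemma}

\begin{proof}
Fix $p\in\cP$, and call $a\in\FF_p^\times$ bad if $\lvert\Kl(a;p)\rvert<\sqrt p/(\log P)^2$. The sum $\Kl(a;p)$ is the one in Theorem~\ref{thm:katz} with $b=a^2$. Hence there are $O(P/(\log P)^2)$ bad residues.

The map $p'\mapsto\varpi_{p'}\bmod\varpi_p$ on $\cP$ has fibres of bounded size. Indeed, suppose that $p'$ and $p''$ have the same image. Then $(\varpi_{p'}-\varpi_{p''})/\varpi_p$ is an integer of $K$. It is $O(1)$ because all three generators have size $P$, and its other conjugates are $O(1)$ by \eqref{e:conj}. So it lies in a fixed finite set.

It follows that the residue $a$ in \eqref{e:aa} is bad for $O(P^2/(\log P)^3)$ pairs $(p,p')$. By symmetry the same is true of $a'$. The total number of pairs is $\asymp P^2/(\log P)^2$. Thus for $\gg P^2/(\log P)^2$ moduli neither residue is bad, and these satisfy the lower bound for $|k_q|$. All moduli have size $P^2$, so a positive proportion of them lie in a single interval $[Q,1.01Q]$ with $Q\asymp P^2$.

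Finally, the difference of two distinct moduli is a nonzero integer of $K$, and its images under the embeddings $\iota\ne\mathrm{id}$ are $O(1)$. Its norm has absolute value at least $1$, so the difference itself is $\gg1$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Define $\eta_0$ by \eqref{e:eta0}, and let $\eta$ and $\sigma$ be as in the statement. Note that $\sigma<\frac13$. Given a large $T$, put $P=T^{\eta/(2-2\eta)}$. Take $Q$ and $\cQ$ from Lemma~\ref{lem:moduli}, and put $X=\frac3{2\pi}TQ$. Then
\[
Q\asymp P^2\asymp X^\eta,\qquad T\asymp X^{1-\eta},
\]
and $Q\le T^{1/2}$ because $\eta<\frac13$.

By Proposition~\ref{prop:average} and Lemma~\ref{lem:moduli}, every $q\in\cQ$ satisfies $|\Sigma(1/q)|\gg X^{2\delta}Q^{-3/2}(\log X)^{-4}$. We sum the squares over $\cQ$ and apply Proposition~\ref{prop:spectral}. For every $\eps'>0$ this gives
\begin{equation}\label{e:final}
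X^{4\delta-2\eta-\eps'}\ll X^{4\sigma+(1-\eta)(1+2\delta)}+X^2T^\delta N(\sigma,T).
\end{equation}
By our assumption on $\sigma$,
\[
4\delta-2\eta-(1-\eta)(1+2\delta)=(1+\eta)(2\delta-1)>4\sigma.
\]
So if $\eps'$ is small, the first term on the right of \eqref{e:final} has smaller order than the left-hand side. Therefore
\[
N(\sigma,T)\gg X^{4\delta-2-2\eta-\eps'}T^{-\delta}\asymp T^{2-\delta}X^{-4(1-\delta)-\eps'}
\]
for all large $T$. In particular $N(\sigma,T)$ is a positive integer, and \eqref{e:count} follows.

Since there is a resonance with $\Re s>\sigma$ in every large dyadic range of heights, we have $G(\Gamma)\ge\sigma$. Letting $\sigma$ and $\eta$ tend to their upper limits gives
\[
G(\Gamma)\ge(1+\eta_0)\Bigl(\frac\delta2-\frac14\Bigr)>\frac\delta2-\frac14.
\]
If $\Gamma\subset\SL_2(\ZZ)$ and $\delta>\frac45$, then $1+\eta_0=\frac{2(\delta+1)}{3(2-\delta)}$, and we obtain \eqref{e:explicit}.
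\end{proof}

\end{document}
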